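\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{theorema}{Theorem~A}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\def\eps{\varepsilon}
\def\dd{\,\mathrm{d}}
\def\Rr{\mathbb{R}}
\def\Tt{\mathbb{T}}
\def\Zz{\mathbb{Z}}
\def\PPP{\mathcal{P}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Lebesgue spectrum and mixing]
{Lebesgue spectrum and mixing\\ in non-integrable flat systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a directional billiard flow in a rational polyhedron in $3$-space can have an ergodic component of positive volume with countable Lebesgue spectrum, and that in a solid made of two boxes an entire directional flow can be mixing. By a theorem of Katok, neither can happen in a rational polygon.
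\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Consider a narrow beam of parallel rays in a polygon or polyhedron with reflecting walls.
Uniformity means that a single ray, followed for a long time, spends the right proportion of its time in every test set.
Mixing means that the whole beam, observed at any single late moment, is spread evenly.
Mixing implies uniformity for almost every ray, but it is a much stronger property.

We show here that directional flows in flat systems, which are never mixing in dimension~$2$, can be mixing in dimension~$3$, and can even have the same spectrum as a Bernoulli flow.

To see the obstacle in dimension~$2$, take an irrational number $\alpha$ and an interval $I$ of the circle $\Tt=\Rr/\Zz$, and consider the \textit{visiting number}
\[
V_n(x)=\vert\{k=0,\ldots,n-1:x+k\alpha\in I\}\vert.
\]
Such numbers are very regular.
Beck and Chen \cite{BC} show that for badly approximable slopes they are close to their expected values even at the microscopic scale, on every finite polysquare translation surface.
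But regularity works against mixing.
If $n$ is the denominator of a convergent of~$\alpha$, then $n\alpha$ is nearly an integer, and $V_n(x)$ is within $2$ of $n\vert I\vert$ for every~$x$.
Suppose that each visit to $I$ delays a ray by a fixed time.
Then at least a fifth of all rays suffer the same total delay, and they return simultaneously to the places where they started.

Katok \cite{katok} proved that this obstacle is always present.
To state his result, we call a polygon or polyhedron $\PPP$ \textit{rational} if the linear parts of the reflections in its faces generate a finite group~$G$.
The \textit{directional flow} in direction $\mathbf{v}$ is then the billiard flow on $\PPP\times G\mathbf{v}$, with Lebesgue measure.
The \textit{special flow} $\varphi_t$ over a measure preserving bijection $S$ under a roof $r>0$ moves the points $(\zeta,u)$, $0\le u<r(\zeta)$, upwards at unit speed, with $(\zeta,r(\zeta))$ and $(S\zeta,0)$ identified.

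\begin{theorema}
No special flow over an interval exchange transformation under a roof of bounded variation is mixing, whatever the invariant measure.
In particular, a directional flow in a rational polygon is not mixing on any invariant set of positive area.
\end{theorema}

A flow has \textit{countable Lebesgue spectrum} if its action on the square integrable functions with mean $0$ is unitarily equivalent to the sum of infinitely many copies of the translation group on $L^2(\Rr)$.
This implies mixing, by the Riemann--Lebesgue lemma.
Our main result is the following.

\begin{thm}\label{thm1}
There is a rational polyhedron in $\Rr^3$, obtained from a box by removing finitely many disjoint triangular prisms, with the following property.
Up to a null set, the phase space of the directional flow in direction $(0,0,1)$ consists of orbits that bounce between two parallel faces, and of two invariant sets of positive measure that are interchanged by time reversal.
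On each of these two sets, the flow has countable Lebesgue spectrum.
\end{thm}

A \textit{rectangle exchange} is a bijection of a square, up to a null set, which translates each of finitely many axis parallel rectangles.
A special flow over it, with a roof that is constant on each rectangle, is a $1$-direction flow in finitely many boxes glued together by translations.
We deduce Theorem~\ref{thm1} from a result on such flows.

\begin{thm}\label{thm2}
There is a rectangle exchange $S$, with pieces $R_1,\ldots,R_J$, such that for almost every $(H_1,\ldots,H_J)\in(0,\infty)^J$, the special flow over $S$ under the roof equal to $H_j$ on $R_j$ has countable Lebesgue spectrum.
\end{thm}

The bouncing orbits in Theorem~\ref{thm1} can be avoided if we ask for mixing only.
Indeed, it is then enough to attach a cube to a box.

\begin{thm}\label{thm3}
Let $c>0$ be irrational.
For almost every $(a,b)\in(1,\infty)^2$, the directional flow in direction $(1,1,1)$ in the solid
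\[
\bigl([0,a]\times[0,b]\times[0,c]\bigr)\cup\bigl([0,1]\times[0,1]\times[-1,0]\bigr)
\]
is mixing on its whole phase space.
\end{thm}

Earlier work on flat systems gives ergodicity and weak mixing.
Kerckhoff, Masur and Smillie \cite{KMS} established unique ergodicity in almost every direction for rational polygons.
Weak mixing is due to Avila and Forni \cite{AF} for typical translation flows, to Arana-Herrera, Chaika and Forni \cite{ACF} for rational polygons outside an explicit family, and to OpenAI \cite{OAI} for triangles with an irrational angle.
In dimension~$3$, Beck, Chen and Yang \cite{BCY} established uniformity in certain polycube translation manifolds.

The closest results on mixing concern roofs that are not locally constant.
Fayad \cite{fayad} found analytic mixing special flows over rotations of~$\Tt^2$, and Fr\k{a}czek and Lema\'nczyk \cite{FL} found piecewise linear ones.
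Fayad, Forni and Kanigowski \cite{FFK} obtained countable Lebesgue spectrum for smooth flows on $\Tt^2$ with a degenerate fixed point.
In all these examples the slope of the roof stretches small sets, whereas our flows can only cut them.
We know of no published example of mixing for a billiard with finitely many flat walls.

The directions in Theorems \ref{thm1} and~\ref{thm3} are special.
We prove nothing about almost every direction in a given polyhedron, or about the full phase space of an irrational polygon.

The key quantity for Theorem~\ref{thm2} is the probability that two random points, in their first $n$ steps, have the same visiting number for every piece.
We show that if this probability is summable over~$n$, then almost every roof gives absolutely continuous spectrum.
For an interval exchange it is at least a constant times~$1/n$, so summability just fails.
We construct an interval exchange for which it is not much larger on average, and run two copies of it at different rates.
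This takes Sections \ref{sec2}--\ref{sec5}, and Section~\ref{sec6} supplies the mirrors.
Theorem~\ref{thm3} is proved by a different method in Sections \ref{sec7}--\ref{sec9}.

We write $e(x)=\exp(2\pi\mathrm{i}x)$, and $\Vert x\Vert$ for the distance from $x$ to~$\Zz$.

\section{Iteration process: one orbit}\label{sec2}

In this section and the next, all implied constants are absolute.

Let $A$ be a large even integer, and let $\alpha=[0;A+1,A,A,\ldots]$, with convergents $p_i/q_i$.
Then $q_0=1$, $q_1=A+1$ and $q_{i+1}=Aq_i+q_{i-1}$, so every $q_i$ is odd.
With $\delta_i=q_i(q_i\alpha-p_i)$, we have
\begin{equation}\label{eq2.1}
Aq_i<q_{i+1}\le(A+1)q_i
\quad\mbox{and}\quad
\frac{1}{A+2}<\vert\delta_i\vert<\frac{1}{A}.
\end{equation}

Let $\chi=1$ on $[0,1/2)$ and $\chi=-1$ on $[1/2,1)$.
Our starting point is the $2$-circle system of Veech \cite{veech}, namely the map
\[
T(x,s)=(x+\alpha,s\chi(x))
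\]
on $\Tt\times\{\pm1\}$.
For $\xi=(x,s)$, let $Z_n(\xi)$ be the sum of the sign coordinates of $\xi,T\xi,\ldots,T^{n-1}\xi$, and let
\[
M_i=\max\{\vert Z_n(\xi)\vert:\xi\in\Tt\times\{\pm1\},\ 0\le n\le q_i\}.
\]
These sums grow like a power of~$n$, an instance of the phenomenon found by Zorich \cite{zorich}.
We need to know their shape.

We call $\tau\in\Rr$ a \textit{crossing time of level $i$} for $\xi$ if $2(q_ix+\tau\delta_i)\in\Zz$.
By \eqref{eq2.1}, these times form an arithmetic progression with difference between $A/2$ and $A/2+1$.

\begin{lem}\label{lem1}
For every $i\ge0$, there is a number $z_i\in[0,M_i]$ with the following property.
For every~$\xi$, there is a continuous function $\Lambda:\Rr\to\Rr$, linear between consecutive crossing times of level $i$ and with slopes alternately $0$ and $\pm z_i$, such that
\begin{equation}\label{eq2.2}
Z_{k'}(\xi)-Z_k(\xi)=\Lambda(k'/q_i)-\Lambda(k/q_i)+O(M_i)
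\end{equation}
whenever $0\le k\le k'\le k+2q_{i+1}$.
\end{lem}

\begin{proof}
Write $p=p_i$ and $q=q_i$, and first replace $\alpha$ by~$p/q$.
The multiples of $1/2q$ cut $\Tt$ into $2q$ open cells, and the sequence $\chi(x+kp/q)$, $0\le k<q$, depends only on the cell that contains~$x$.
Since $q$ is odd, the number of its terms equal to $-1$ is $(q-1)/2$ if $\{qx\}<1/2$, and $(q+1)/2$ if $\{qx\}>1/2$.
The product of the $q$ terms is therefore $1$ and $-1$ on alternate cells, which we call \textit{active} and \textit{passive} respectively.
An orbit that starts in an active cell has a sequence of signs with period~$q$.
Let $z_i$ be the absolute value of their sum over a period.
This does not depend on the active cell, because rotation by $p/q$ permutes these cells transitively.

Now return to~$\alpha$, and cut the orbit of $\xi$ into blocks of $q$ consecutive points.
The $j$-th block starts over the point $x+j\delta_i/q$.
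As $\tau$ runs between two consecutive crossing times, the point $x+\tau\delta_i/q$ stays in one cell.
Call the $j$-th block \textit{regular} if $j$ is at distance at least $1$ from every crossing time.
It then starts at distance at least $\vert\delta_i\vert/q$ from the ends of its cell.
Since $\vert k\alpha-kp/q\vert<\vert\delta_i\vert/q$ for $0\le k<q$, it sees the same values of $\chi$ as the rational orbit does.

Consider the regular blocks between two consecutive crossing times.
If the cell is active, then the signs repeat with period~$q$, and all these blocks have the same sum~$\pm z_i$.
We take this as the slope of~$\Lambda$, and note that $z_i\le M_i$.
If the cell is passive, then consecutive blocks have opposite sums, so any run of them contributes at most~$M_i$.
Here we give $\Lambda$ the slope~$0$.
The range in \eqref{eq2.2} involves $O(1)$ crossing times, and hence $O(1)$ irregular or incomplete blocks, each of which causes an error $O(M_i)$.
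\end{proof}

The next result shows that the main term in \eqref{eq2.2} can dominate the error.

\begin{lem}\label{lem2}
If $A$ is sufficiently large, then $M_i\le2z_i$ for every $i\ge0$.
\end{lem}

\begin{proof}
We have $M_0=z_0=1$.
Suppose that $M_i\le2z_i$.
In an interval of length at most $A+1$, the slope of $\Lambda$ is non-zero on a set of length at most $A/2+O(1)$.
Thus \eqref{eq2.2} gives
\[
M_{i+1}\le(A/2+O(1))z_i.
\]
Next, choose $\xi$ so that its first three blocks of level $i+1$ are regular and start in the same active cell.
Then
\[
z_{i+1}=\vert Z_{k+q_{i+1}}(\xi)-Z_k(\xi)\vert,
\quad
0\le k\le2q_{i+1}.
\]
Choose $k$ in this range so that $k/q_i$ is within $1$ of a time at which an active cell of level $i$ is entered.
Up to a length $O(1)$, the interval from $k/q_i$ to $(k+q_{i+1})/q_i$ then consists of one passage through an active cell and one through a passive cell.
Hence \eqref{eq2.2} gives $z_{i+1}=(A/2+O(1))z_i$, and so $M_{i+1}\le2z_{i+1}$ if $A$ is large.
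\end{proof}

\section{Iteration process: four orbits}\label{sec3}

We first explain the idea.
At level~$i$, each sum $Z_k$ looks like a broken line.
If one of four such lines has a corner where the other three are straight, then their sum has a corner too, and cannot stay near one value.
This makes a gap in every level set of the sum, and gaps at many levels force the level set to be thin.

\begin{lem}\label{lem3}
There is an absolute constant $B\ge1$ such that the following holds for all sufficiently large~$A$.
Suppose that the points $\xi_l=(x_l,s_l)$, $l=1,\ldots,4$, satisfy
\begin{equation}\label{eq3.1}
\Vert2q_i(x_1-x_l)\Vert\ge B/A,
\quad
l=2,3,4.
\end{equation}
Let $U_k=\pm Z_k(\xi_1)\pm\ldots\pm Z_k(\xi_4)$, with any fixed signs, and let $w\in\Zz$.
Then among any $q_{i+1}$ consecutive non-negative integers, there are $6q_i$ consecutive integers $k$ with $U_k\ne w$.
\end{lem}

\begin{proof}
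If $A$ is large in terms of~$B$, then there is a crossing time $\tau$ for $\xi_1$ such that the given range contains all the integers between $q_i(\tau-B)$ and $q_i(\tau+B)$.
By \eqref{eq2.1} and \eqref{eq3.1}, no other crossing time of the four points lies within $B/2$ of~$\tau$.
On the interval $[\tau-B/2,\tau+B/2]$, three of the four functions given by Lemma~\ref{lem1} are therefore linear, while the slope of the fourth changes once, by $\pm z_i$ at~$\tau$.
Let $k_-,k_0,k_+$ be the integer parts of $q_i(\tau-B/2)$, $q_i\tau$ and $q_i(\tau+B/2)$.
Lemmas \ref{lem1} and~\ref{lem2} give
\[
\vert U_{k_-}-2U_{k_0}+U_{k_+}\vert=(B/2+O(1))z_i.
\]
For one of these three integers~$k$, we thus have $\vert U_k-w\vert\ge(B/8-O(1))z_i$.
During the next $6q_i$ steps, the sum changes by at most $24M_i\le48z_i$.
Since $z_i>0$, it is enough to take $B$ large.
\end{proof}

We now fix~$B$, and then fix a sufficiently large even integer $A\ge(32B)^4$.

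For $n\ge0$ and $h\in\Tt$, we say that the level $i$ is \textit{useful} if
\begin{equation}\label{eq3.2}
\min\{\Vert2q_in\alpha\Vert,\Vert2q_ih\Vert,\Vert2q_i(h+n\alpha)\Vert\}\ge B/A,
\end{equation}
and we denote by $\nu(n,h)$ the number of useful levels.
Let $\Gamma_n(h)$ be the probability that $Z_n(x,s)=Z_n(x+h,s')$, where $x,s,s'$ are independent and uniformly distributed.

\begin{lem}\label{lem4}
We have $\Gamma_n(h)\le\exp(-\nu(n,h)/(A+1))$.
\end{lem}

\begin{proof}
Write $\xi=(x,s)$ and $\xi'=(x+h,s')$.
Then
\[
Z_n(T^k\xi)-Z_n(T^k\xi')=Z_n(\xi)-Z_n(\xi')+U_k,
\]
where
\[
U_k=-Z_k(\xi)+Z_k(\xi')+Z_k(T^n\xi)-Z_k(T^n\xi').
\]
The distribution of $(\xi,\xi')$ is invariant under $T\times T$.
Averaging over~$k$, we see that it suffices to prove the stated bound for the upper density of the set $E=\{k\ge0:U_k=w\}$, for any $\xi,\xi'$ as above and any~$w$.

Let $d_i$ be the supremum of the densities of $E$ in ranges of at least $2q_i$ consecutive non-negative integers, so that $d_{i+1}\le d_i\le1$.
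Suppose that $i$ is useful, and take a range of length $N\ge2q_{i+1}$.
It contains at least $N/2q_{i+1}$ disjoint ranges of length~$q_{i+1}$.
By Lemma~\ref{lem3}, each of these contains a gap of $E$ of length~$6q_i$.
Remove the middle third of each of these gaps.
This removes at least $N/(A+1)$ integers, none of them in~$E$, and leaves ranges of length at least~$2q_i$.
Hence
\[
d_{i+1}\le\left(1-\frac{1}{A+1}\right)d_i,
\]
and the result follows on iterating.
\end{proof}

\section{Construction of the rectangle exchange}\label{sec4}

The exponent in Lemma~\ref{lem4} is small.
We amplify it by using many translates of the same system.
Let $K=A^2$ and $X=\Tt\times\{\pm1\}^K$, with the uniform probability measure.
For $\beta\in\Tt^K$, define an interval exchange of $X$ by
\[
T_\beta(x,s_1,\ldots,s_K)=(x+\alpha,s_1\chi(x-\beta_1),\ldots,s_K\chi(x-\beta_K)).
\]
The sum of the vectors of signs over the first $n$ steps is
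\[
\mathbf{Z}_n(\xi)=(Z_n(x-\beta_1,s_1),\ldots,Z_n(x-\beta_K,s_K)).
\]
Let $\pi(n)$ be the probability that $\mathbf{Z}_n(\xi)=\mathbf{Z}_n(\xi')$ for independent points $\xi,\xi'\in X$.

\begin{lem}\label{lem5}
For almost every~$\beta$, we have $\sum_{n\le N}\pi(n)\ll_\beta N^{1/3}$ for all $N\ge1$.
\end{lem}

\begin{proof}
If the circle coordinates of $\xi$ and $\xi'$ are fixed and $\beta$ is random, then the $K$ coincidences are independent events.
Lemma~\ref{lem4} therefore gives
\begin{equation}\label{eq4.1}
\int_{\Tt^K}\pi(n)\dd\beta=\int_\Tt\Gamma_n(h)^K\dd h\le\int_\Tt A^{-\nu(n,h)}\dd h.
\end{equation}

Let $I\subset\{0,\ldots,m-1\}$, and let $\gamma_i$, $i\in I$, be any real numbers.
Consider the set of $h\in\Tt$ such that
\begin{equation}\label{eq4.2}
\Vert2q_i(h+\gamma_i)\Vert<B/A
\quad\mbox{for every }i\in I.
\end{equation}
A single inequality defines $2q_i$ equally spaced intervals of length $\ell_i=B/Aq_i$.
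For $i<i'$, an interval of length $\ell_i$ meets at most $2q_{i'}\ell_i+2\le4q_{i'}\ell_i$ of the intervals of level~$i'$.
By induction, the set \eqref{eq4.2} is covered by intervals of length at least $1/q_m$ and of total length at most $(4B/A)^{\vert I\vert}$.
The points $n\alpha$, $0\le n<q_m$, are more than $1/2q_m$ apart, so at most $3q_m(4B/A)^{\vert I\vert}$ of them lie in this set.

For each pair $(n,h)$, partition the levels below $m$ into the set $I_0$ of useful levels and sets $I_1,I_2,I_3$ on which the first, second and third terms in \eqref{eq3.2} respectively are less than~$B/A$.
For a given partition, there are at most $3q_m(4B/A)^{\vert I_1\vert}$ possible values of $n<q_m$.
For each of these, the possible values of $h$ have measure at most $(4B/A)^{\vert I_2\vert+\vert I_3\vert}$, and $A^{-\nu(n,h)}\le A^{-\vert I_0\vert}$.
Summing \eqref{eq4.1} over $n$ and using $A^m\le q_m\le(2A)^m$, we obtain
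\[
\int_{\Tt^K}\sum_{n<q_m}\pi(n)\dd\beta\le4^m\cdot3q_m\left(\frac{4B}{A}\right)^m\le3(32B)^m\le3q_m^{1/4}.
\]
The series $\sum_mq_m^{-1/3}\sum_{n<q_m}\pi(n)$ thus has a finite integral, and so converges for almost every~$\beta$.
The result follows, in view of \eqref{eq2.1}.
\end{proof}

Now take $v\in(0,1)$, let $g$ be the characteristic function of $[0,v)$, and define
\begin{equation}\label{eq4.3}
S(\xi,\eta)=(T_\beta\xi,T_\beta^{g(x)}\eta),
\quad
(\xi,\eta)\in X\times X,
\end{equation}
where $x$ is the circle coordinate of~$\xi$.
Thus the second copy of $T_\beta$ runs at rate~$v$.
The space $X\times X$ is a union of $4^K$ unit squares, which we assemble into one square.
We cut it into rectangles $R_1,\ldots,R_J$ on each of which $S$ is a translation, and $g$ and all the sign coordinates are constant.
Let $Y_n(\zeta)\in\Zz^J$ be the vector of visiting numbers of $R_1,\ldots,R_J$ for the points $\zeta,S\zeta,\ldots,S^{n-1}\zeta$.
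Let $\Pi(n)$ be the probability that $Y_n(\zeta)=Y_n(\zeta')$ for independent points $\zeta,\zeta'$.

\begin{lem}\label{lem6}
For almost every $(\beta,v)$, the series $\sum_n\Pi(n)$ converges.
\end{lem}

\begin{proof}
Fix $\beta$ as in Lemma~\ref{lem5}.
The vector $Y_n(\xi,\eta)$ determines $\mathbf{Z}_n(\xi)$ and $\mathbf{Z}_m(\eta)$, where $m=\sum_{k<n}g(x+k\alpha)$.
Since $\alpha$ is badly approximable, we have $\vert m-nv\vert\le C\log(n+2)$, with $C$ depending only on~$A$; see \cite[Chapter~2]{KN}.
For fixed $m$ and~$m'$, the probability that $\mathbf{Z}_m(\eta)=\mathbf{Z}_{m'}(\eta')$ is at most $(\pi(m)\pi(m'))^{1/2}$, by the Cauchy--Schwarz inequality.
Conditioning on $\xi$ and~$\xi'$, we obtain
\[
\Pi(n)\le\pi(n)\max\{\pi(m):\vert m-nv\vert\le C\log(n+2)\}.
\]
For $n\ge1$, each $m$ occurs in this maximum for a set of $v$ of measure $O(n^{-1}\log(n+2))$, and only values $m\ll n$ occur.
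By Lemma~\ref{lem5}, the integral of the maximum over $v$ is $O(n^{-2/3}\log(n+2))$.
The same lemma shows that $\sum_n\pi(n)n^{-2/3}\log(n+2)$ converges.
\end{proof}

We also need ergodicity, which follows from a classical argument on jumps; compare \cite{veech}.

\begin{lem}\label{lem7}
For almost every $(\beta,v)$, the map $S$ is ergodic.
\end{lem}

\begin{proof}
Consider the points $y-k\alpha$, where $0\le k<q_i$ and $y$ is one of $0$, $v$, $\beta_j$ and $\beta_j+1/2$, $1\le j\le K$.
We have $\Vert2k\alpha\Vert\gg1/\vert k\vert$ for $k\ne0$.
Hence, for small $\eps>0$, these points are more than $2\eps/q_i$ apart outside a set of $(\beta,v)$ of measure $O(\eps)$, uniformly in~$i$.
By Fatou's lemma, for almost every $(\beta,v)$ there exists $\eps>0$ such that this separation holds for infinitely many~$i$.
We let $i\to\infty$ through these values.

Let $U$ be the unitary operator of composition with $T_\beta$ on $L^2(X)$.
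Take an $S$-invariant function in $L^2(X\times X)$, and expand it in the products $\prod_{j\in E}s_j$ of the signs of~$\xi$, where $E\subset\{1,\ldots,K\}$.
Each coefficient is a function $G:\Tt\to L^2(X)$ satisfying
\[
G(x)=w(x)G(x+\alpha),
\quad\mbox{where}\quad
w(x)=U^{g(x)}\prod_{j\in E}\chi(x-\beta_j).
\]
Put $w_i(x)=\prod_{k<q_i}w(x+k\alpha)$.
Since $\Vert q_i\alpha\Vert\to0$ and translations are continuous in~$L^2$, we have $w_iG-G\to0$ in~$L^2$.

Suppose that $w$ is multiplied by the operator $\lambda$ as $x$ passes the point~$y$.
Let $D_i$ be the union of the $q_i$ intervals of length $\eps/q_i$ immediately to the left of the points $y-k\alpha$.
This set has measure~$\eps$, and $w_i(x+\eps/q_i)=\lambda w_i(x)$ on it.
Comparing the relation $w_iG-G\to0$ at $x$ and at $x+\eps/q_i$, we find that the integral of $\Vert\lambda G(x)-G(x)\Vert^2$ over $D_i$ tends to~$0$.
The integrand is invariant under the rotation, because the unitary operators $w(x)$ commute with~$\lambda$.
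It is therefore constant, and so $\lambda G=G$.

If $E$ is non-empty, then we can take $\lambda=-1$, so that $G=0$.
The same argument with $U$ replaced by $1$ shows that $T_\beta$ is ergodic.
If $E$ is empty, then the jump at $v$ gives $UG=G$.
Thus $G$ is independent of~$x$, and its value is a constant function on~$X$.
\end{proof}

\section{Proof of Theorem~\ref{thm2}}\label{sec5}

We begin with a formula for any special flow whose roof $r$ is bounded and satisfies $r\ge\gamma_0>0$.
Define $r_n$ for all $n\in\Zz$ by $r_0=0$ and $r_{n+1}=r_n+r\circ S^n$.
Let $f$ and $f'$ be bounded functions on the base, let $\psi\in L^2(\Rr)$ be supported in $[0,\gamma_0]$, and put
\[
F(\zeta,u)=f(\zeta)\psi(u)
\quad\mbox{and}\quad
F'(\zeta,u)=f'(\zeta)\psi(u).
\]
Functions of this form and their images under the flow span~$L^2$, even when $f$ is restricted to a countable dense family.
The spectral measure $\mu_{F,F'}$ satisfies
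\[
\int e(\theta t)\dd\mu_{F,F'}(\theta)=\langle F\circ\varphi_t,F'\rangle
=\sum_{n\in\Zz}\int f(S^n\zeta)\overline{f'(\zeta)}\,\Psi(t-r_n(\zeta))\dd\zeta,
\]
where $\Psi(t)=\int\psi(u+t)\overline{\psi(u)}\dd u$.
For any $t$ and~$\zeta$, at most two terms are non-zero, so the series converges boundedly.
Taking Fourier transforms, we obtain
\begin{equation}\label{eq5.1}
\mu_{F,F'}=\vert\widehat{\psi}\vert^2\sum_{n\in\Zz}a_n,
\quad\mbox{where}\quad
a_n(\theta)=\int f(S^n\zeta)\overline{f'(\zeta)}\,e(-\theta r_n(\zeta))\dd\zeta,
\end{equation}
in the sense of tempered distributions.

Now let $S$ be the map \eqref{eq4.3}, with $(\beta,v)$ as in Lemmas \ref{lem6} and~\ref{lem7}.
Write $H_j=\gamma+\sigma_j$, and let $(\gamma,\sigma)$ range over an arbitrary compact box $\Omega$ on which $\gamma\ge\gamma_0>0$ and $\sigma_j\ge0$.
By Fubini's theorem, it suffices to treat almost every point of~$\Omega$.
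We have $r_n=\gamma n+\sigma\cdot Y_n$, where $Y_{-n}=-Y_n\circ S^{-n}$.
Thus $a_n=e(-\theta\gamma n)b_n$, where $b_n$ does not depend on~$\gamma$.

\begin{lem}\label{lem8}
Let $I$ be a compact interval not containing~$0$, and suppose that $\vert f\vert,\vert f'\vert\le1$.
For every finite set $\mathcal{N}\subset\Zz$, we have
\[
\int_\Omega\int_I\biggl\vert\sum_{n\in\mathcal{N}}a_n(\theta)\biggr\vert^2\dd\theta\dd\gamma\dd\sigma
\ll\sum_{n\in\mathcal{N}}\Pi(\vert n\vert),
\]
where the implied constant depends only on $I$ and~$\Omega$.
\end{lem}

\begin{proof}
Fix $\theta\in I$.
The sum is periodic in~$\gamma$, with period $1/\vert\theta\vert$.
By Parseval's identity, the integral over $\gamma$ is $O(\sum_{n\in\mathcal{N}}\vert b_n\vert^2)$.

Choose an integrable function $\Phi\ge0$ on $\Rr^J$ which is at least $1$ on the range of~$\sigma$, and whose Fourier transform is supported in $[-1,1]^J$.
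Expanding the square, we obtain
\[
\int\vert b_n\vert^2\Phi(\sigma)\dd\sigma
\le\iint\bigl\vert\widehat{\Phi}\bigl(\theta(Y_n(\zeta)-Y_n(\zeta'))\bigr)\bigr\vert\dd\zeta\dd\zeta'.
\]
Only $O(1)$ values of the integer vector $Y_n(\zeta)-Y_n(\zeta')$ contribute.
By the Cauchy--Schwarz inequality, each has probability at most $\Pi(\vert n\vert)$.
\end{proof}

Lemmas \ref{lem6} and~\ref{lem8} show that $\sum_na_n$ converges in $L^2(\Omega\times I)$.
For almost every point of~$\Omega$, a subsequence of its partial sums converges in $L^2(I)$.
By \eqref{eq5.1}, the measure $\mu_{F,F'}$ then has density $\vert\widehat{\psi}\vert^2\sum_na_n$ in the interior of~$I$.
We need only countably many choices of $f$, $f'$ and~$I$.
Hence, for almost every point of~$\Omega$, the spectrum is absolutely continuous on $\Rr\setminus\{0\}$.
By Lemma~\ref{lem7}, only the constant functions have spectral measure concentrated at~$0$.

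It remains to show that the multiplicity is infinite at almost every~$\theta$.
As in \cite{FFK}, we do this with functions that have very small correlations.
Fix $k\ge1$ and $\psi\ne0$, and for positive integers $N$ consider
\[
f_j(\zeta)=e(jNx^2),
\quad
j=1,\ldots,k,
\]
where $x\in[0,1)$ is the first circle coordinate of~$\zeta$.
Let $a_n^{jj'}$ correspond to $f=f_j$ and $f'=f_{j'}$.
Then $a_0^{jj}=1$.
In all other cases, $j\{x+n\alpha\}^2-j'x^2$ is piecewise a non-constant polynomial, and $r_n$ is a step function, so that $a_n^{jj'}\to0$ pointwise and boundedly as $N\to\infty$.
Lemma~\ref{lem8} bounds the tails of the series uniformly in~$N$.
The matrix $(\sum_na_n^{jj'})$ therefore tends to the identity matrix in $L^2(\Omega\times I)$, and almost everywhere along a subsequence.

Consequently, for almost every point of $\Omega$ and almost every $\theta\in I$, this matrix is non-singular for some~$N$.
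After multiplication by $\vert\widehat{\psi}(\theta)\vert^2$, which is non-zero almost everywhere, it is the Gram matrix of $k$ vectors in the fibre over $\theta$ of the spectral decomposition.
This fibre thus has dimension at least~$k$.
Since $k$ and $I$ are arbitrary, the proof of Theorem~\ref{thm2} is complete.

\section{Proof of Theorem~\ref{thm1}}\label{sec6}

We realize the flow in Theorem~\ref{thm2} by mirrors, in the spirit of the optical simulations of Reif, Tygar and Yoshida \cite{RTY}.
Use coordinates $(x,y,z)$, and rescale so that $S$ acts on the square $[0,1]^2\times\{0\}$.

For each~$j$, let $(x_j,y_j)$ and $(x'_j,y'_j)$ be the centres of $R_j$ and~$SR_j$.
For a parameter $L_j\ge10$, consider the path with successive vertices
\begin{gather*}
(x_j,y_j,0),\quad(x_j,y_j,10j),\quad(10,y_j,10j),\quad(10,L_j,10j),\quad(20,L_j,10j),\\
(20,y'_j,10j),\quad(20+10j,y'_j,10j),\quad(20+10j,y'_j,-10j),\\
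(x'_j,y'_j,-10j),\quad(x'_j,y'_j,0).
\end{gather*}
Its length is $2L_j$ plus a constant.
We may therefore choose the parameters so that the vector $(H_1,\ldots,H_J)$ of lengths satisfies the conclusion of Theorem~\ref{thm2}.

Send a beam upwards from $R_j$ along this path, with a plane mirror at each of the eight turns.
The normals of the mirrors are, in order,
\begin{gather*}
(1,0,-1),\quad(1,-1,0),\quad(1,-1,0),\quad(1,1,0),\\
(1,1,0),\quad(1,0,1),\quad(1,0,-1),\quad(1,0,1).
\end{gather*}
The second and third reflections have equal linear parts, and so do the fourth and fifth.
The linear parts of the other four have product equal to the identity.
The composition of the eight reflections is thus a translation, and the ray from any point $\zeta\in R_j$ reaches $S\zeta$, moving upwards, at time~$H_j$.

At each turn, the beam meets the mirror in a diagonal section of an axis parallel box with sides at most~$1$.
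This section cuts the box into two triangular prisms, and the beam uses only one of them.
Let $\PPP$ be a large axis parallel box with all the unused prisms removed.
These prisms are pairwise disjoint, and the reflections in the faces of $\PPP$ generate the symmetry group of the cube.

No beam is obstructed.
The horizontal parts of the $j$-th beam lie within $1/2$ of the heights~$\pm10j$, where they meet only the prisms at their own turns.
Its first and last vertical parts lie above $R_j$ and below~$SR_j$, and the nearby prisms of other beams lie above $R_i$ or below $SR_i$ with $i\ne j$.
Finally, no other beam has a prism near the plane $x=20+10j$, along which the $j$-th beam descends.

The beams, with their velocities, therefore form an invariant set of positive measure on which the billiard flow is the special flow of Theorem~\ref{thm2}.
Reversing the velocities gives a second such set.
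An axis parallel ray can hit a sloping face in only two directions, and these two sets account for both directions at every point of every sloping face.
Almost every other axis parallel orbit thus meets only faces perpendicular to it, and bounces between two of them.
This completes the proof of Theorem~\ref{thm1}.

\section{The two-box solid: choice of scales}\label{sec7}

We turn to Theorem~\ref{thm3}, and start the notation afresh.

The velocities are $(\pm1,\pm1,\pm1)$.
Whenever the particle reaches the plane $z=0$ from above, record the point $(\pm x,\pm y)$ of the torus $(\Rr/2a\Zz)\times(\Rr/2b\Zz)$, where the signs are those of the horizontal components of the velocity.
The particle enters the cube exactly when $x,y<1$.
It then stays there for time~$2$, which is a full period of its horizontal motion in the cube.
So it comes out at the same point, with the same horizontal velocity, and the cube causes nothing but a delay.
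The round trip in the large box takes time $2c$ and translates the recorded point by $(2c,2c)$.

After rescaling the torus and halving the time, the directional flow is thus the special flow over the rotation $S\zeta=\zeta+\alpha$ of $\Tt^2$ under the roof~$r$, where
\begin{equation}\label{eq7.1}
\alpha=(\alpha_1,\alpha_2)=(c/a,c/b),
\quad
r=c+\mathbf{1}_W,
\end{equation}
and $W$ is a rectangle with sides $\alpha_1/c$ and~$\alpha_2/c$.
For $n\ge0$, we have $r_n=cn+V_n$, where $V_n(\zeta)$ is the visiting number of $W$ for the points $\zeta+k\alpha$, $0\le k<n$.

\begin{remark}
If $c$ is rational, then the roof takes its values in a discrete subgroup of~$\Rr$, and the flow has a non-constant eigenfunction.
The condition on $c$ in Theorem~\ref{thm3} is therefore necessary.
\end{remark}

Following Roth \cite{roth}, we examine $V_n$ on rectangles of many shapes, all with area roughly~$1/n$.
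Let $m$ be a large integer, and let $\eps$ be the largest power of $2$ not exceeding $m^{-1/100}$.
For every integer $i$ with $m/3\le i\le2m/3$, put
\[
\delta_1=\eps2^{i-m}
\quad\mbox{and}\quad
\delta_2=2^{-i}.
\]
We say that $i$ is \textit{good} if neither of the systems
\begin{gather}
\Vert(q+\kappa_j/c)\alpha_j\Vert\le\delta_j\quad(j=1,2),\qquad\vert q\vert\le2^m,\quad\kappa_1,\kappa_2\in\{0,\pm1\},\label{eq7.2}\\
\Vert q\alpha_j\Vert\le\delta_j/\eps\quad(j=1,2),\qquad\vert q\vert\le\eps^22^m,\label{eq7.3}
\end{gather}
has a solution in integers that are not all zero.

\begin{lem}\label{lem9}
For almost every $\alpha\in\Rr^2$ and every sufficiently large~$m$, at least $m/4$ values of $i$ are good.
\end{lem}

\begin{proof}
There are ten systems, each of the form
\[
\Vert(q+\rho_j)\alpha_j\Vert\le\lambda_{ij}\quad(j=1,2),\qquad\vert q\vert\le Q.
\]
Here $\lambda_{i1}\lambda_{i2}=\eps/Q$, the number $\lambda_{i2}$ is proportional to~$2^{-i}$, and each $\lambda_{ij}$ is a power of $2$ between $Q^{-3/4}$ and~$Q^{-1/4}$.
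It suffices to show that each system has at most $m/200$ non-trivial solutions $(i,q)$.
We restrict $\alpha$ to a unit square.
By the Borel--Cantelli lemma, we may ignore sets of $\alpha$ whose measures are summable over~$m$.

Since $c$ is irrational, $q+\rho_j$ can vanish only if $q=\rho_j=0$.
For a non-trivial solution, the other inequality then reads $\Vert\alpha_{3-j}/c\Vert\le\lambda_{i,3-j}$, and for almost every $\alpha$ this fails when $m$ is large.
Any other pair $(i,q)$ is a solution on a set of measure $O(\eps/Q)$.
We may therefore confine ourselves to the range $Q^{0.9}<\vert q\vert\le Q$.

By means of the Fej\'er kernel, the characteristic function of $\Vert x\Vert\le\lambda$ is bounded above by a trigonometric polynomial of degree less than $1/\lambda$ with coefficients $O(\lambda)$.
The number of solutions is thus at most $O(\eps m)+\vert\Sigma\vert$, where
\[
\Sigma=\sum_q\sum_{(h,k)\ne(0,0)}C(h,k)\,e\bigl(h(q+\rho_1)\alpha_1+k(q+\rho_2)\alpha_2\bigr).
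\]
Here $C(h,k)\ll\eps\nu(h,k)/Q$, and $\nu(h,k)$ is the number of $i$ for which $\vert h\vert<1/\lambda_{i1}$ and $\vert k\vert<1/\lambda_{i2}$.
There are $O(Q^{3/4})$ relevant pairs with $hk=0$, and for each of them the sum over $q$ has $L^1$-norm $O(\log Q)$.
These terms have total $L^1$-norm $O(m^2Q^{-1/4})$, and may be ignored.

Let $\Sigma'$ be the sum of the other terms.
We bound the characteristic function of the square by a non-negative function with Fourier transform supported in $[-1,1]^2$, and obtain
\begin{equation}\label{eq7.4}
\int\vert\Sigma'\vert^2\dd\alpha\ll\frac{\eps^2}{Q^2}\sum\nu(h,k)\nu(h',k'),
\end{equation}
where the sum is over non-zero $h,k,h',k'$ and over $q,q'$ in our range such that
\begin{equation}\label{eq7.5}
\vert h(q+\rho_1)-h'(q'+\rho_1)\vert\le1
\quad\mbox{and}\quad
\vert k(q+\rho_2)-k'(q'+\rho_2)\vert\le1.
\end{equation}
Put $\Delta=hk'-h'k$.

Suppose first that $\Delta\ne0$.
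Then $h,k,h',k'$ determine $(q,q')$ up to $O(1)$ choices.
We have $\vert hk\vert\le Q/\eps$, and \eqref{eq7.5} gives $h'\ll Q^{0.1}\vert h\vert$ and $k'\ll Q^{0.1}\vert k\vert$.
Hence $hk'\ll Q^{1.2}$ and
\[
\Delta q=k'(hq-h'q')-h'(kq-k'q')\ll Q^{0.2}\vert hk\vert,
\]
so that $\Delta\ll Q^{0.4}$.
Choosing the products $hk'$ and $h'k$ and using the divisor bound, we find $O(Q^{1.7})$ quadruples.
They contribute $O(m^2Q^{-0.3})$ to \eqref{eq7.4}.

Suppose next that $\Delta=0$.
Then $(h,k)=g(h_0,k_0)$ and $(h',k')=g'(h_0,k_0)$, with integers $h_0,k_0$ and coprime integers $g>0$ and~$g'$.
By \eqref{eq7.5}, there are at most three values of $gq-g'q'$, and so $O(Q/\max\{g,\vert g'\vert\})$ pairs $(q,q')$.
Also
\[
\sum_{h_0,k_0\ne0}\nu(h,k)\nu(h',k')
\ll\frac{1}{g\vert g'\vert}\sum_{i,i'}\min\left\{\frac{1}{\lambda_{i1}\lambda_{i'2}},\frac{1}{\lambda_{i'1}\lambda_{i2}}\right\}
\ll\frac{mQ}{\eps g\vert g'\vert},
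\]
since the minimum is equal to $2^{-\vert i-i'\vert}Q/\eps$.
These terms contribute $O(\eps m\sum_{g,g'}\vert gg'\vert^{-3/2})=O(\eps m)$ to \eqref{eq7.4}.

By Chebyshev's inequality, $\vert\Sigma'\vert>m/1000$ on a set of measure $O(\eps/m)$, and this is summable over~$m$.
\end{proof}

\section{The two-box solid: iteration process}\label{sec8}

Each good shape yields a small gain in an $L^2$-inequality, and we multiply these gains together.
The scheme is modelled on the induction on scales of Dyatlov and Jin \cite{DJ}.

\begin{lem}\label{lem10}
Let $\alpha$ satisfy the conclusion of Lemma~\ref{lem9}.
For every sufficiently large $n$ and every complex number $\omega$ with $\vert\omega\vert=1$, we have
\[
\left\vert\int_{\Tt^2}\omega^{V_n(\zeta)}\dd\zeta\right\vert\le\exp\bigl(-\vert1-\omega\vert^2(\log n)^{9/10}\bigr).
\]
\end{lem}

\begin{proof}
Let $2^{m-1}<n\le2^m$, let $i$ be good, and put $L=4/\eps^2$.
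The \textit{corner points} are the corners of the rectangles $W-k\alpha$, $0\le k<n$.
They have two properties.

(i) Every closed $\delta_1\times\delta_2$ rectangle contains at most one corner point.
This is immediate from \eqref{eq7.2}.

(ii) Every open $L\delta_1\times L\delta_2$ rectangle contains a corner point.
Indeed, consider the unimodular lattice of points $(q\alpha_1-p_1,q\alpha_2-p_2,q)$.
By \eqref{eq7.3}, the centred box with half-sides $\delta_1/\eps$, $\delta_2/\eps$ and $\eps^22^m$ contains no non-zero lattice point.
Its volume is~$8\eps$, so by Minkowski's second theorem its third successive minimum is at most~$1/\eps$.
Hence every translate of the interior of this box, dilated by~$2/\eps$, contains a lattice point.
The dilated box has sides $L\delta_1$, $L\delta_2$ and $\eps2^{m+2}<n$, and (ii) follows.

On an open rectangle without corner points, the characteristic function of each $W-k\alpha$ depends on only one of the coordinates $x$ and~$y$.
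There $\omega^{V_n}=u(x)v(y)$ almost everywhere, with $\vert u\vert=\vert v\vert=1$.
On an open rectangle with a single corner point $(x_0,y_0)$, the same holds with an extra factor $\omega^{\pm1}$ on the quadrant $x>x_0$, $y>y_0$.

For a dyadic interval $J\subset\Tt$ and a dyadic length~$\delta$, put
\[
G_J(x)=\frac{1}{\vert J\vert}\int_J\omega^{V_n(x,y)}\dd y
\quad\mbox{and}\quad
E(\delta)=\delta\sum_{\vert J\vert=\delta}\int_\Tt\vert G_J(x)\vert^2\dd x.
\]
Then $E(\delta)\le E(\delta/2)\le1$.
Fix $J$ of length $2L\delta_2$, and divide it into $4L$ dyadic intervals $J'$ of length $\delta_2/2$.
Let $D(x)=\max_{J'}\vert G_{J'}(x)-G_J(x)\vert$.
The estimates below hold for almost every~$x$.

By (i), some $J'$ has no corner point over $[x,x+\delta_1]$ in its interior.
For this interval, $\vert G_{J'}(x)\vert=\vert G_{J'}(x+\delta_1)\vert$, and so
\begin{equation}\label{eq8.1}
\vert G_J(x)\vert\le\vert G_J(x+\delta_1)\vert+D(x)+D(x+\delta_1).
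\end{equation}
By (ii), there are an integer $l$ with $0\le l<L$ and a corner point $(x_0,y_0)$ such that $y_0$ is in the middle half of $J$ and $x'<x_0<x'+\delta_1$, where $x'=x+l\delta_1$.
Choose two of the intervals~$J'$, say $J_-\subset[y_0-\delta_2,y_0]$ and $J_+\subset[y_0,y_0+\delta_2]$.
By (i), the open $2\delta_1\times2\delta_2$ rectangle centred at $(x_0,y_0)$ has no other corner point.
With $\lambda=u(x'+\delta_1)/u(x')$, we therefore have
\[
G_{J_-}(x'+\delta_1)=\lambda G_{J_-}(x')
\quad\mbox{and}\quad
G_{J_+}(x'+\delta_1)=\lambda\omega^{\pm1}G_{J_+}(x').
\]
Replacing both $G_{J_-}$ and $G_{J_+}$ by $G_J$ and subtracting, we obtain
\begin{equation}\label{eq8.2}
\vert1-\omega\vert\,\vert G_J(x')\vert\le2D(x')+2D(x'+\delta_1).
\end{equation}
Applying \eqref{eq8.1} $l$ times and then \eqref{eq8.2}, we deduce that
\[
\vert1-\omega\vert\,\vert G_J(x)\vert\le4\sum_{j=0}^LD(x+j\delta_1).
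\]
Now $G_J$ is the mean of the $4L$ functions~$G_{J'}$, and so
\[
D^2\le\sum_{J'}\vert G_{J'}-G_J\vert^2=\sum_{J'}\vert G_{J'}\vert^2-4L\vert G_J\vert^2.
\]
Taking $L^2$-norms and summing over~$J$, we arrive at the inequality
\begin{equation}\label{eq8.3}
E(\delta_2/2)\ge\left(1+\frac{\vert1-\omega\vert^2}{256L^3}\right)E(2L\delta_2).
\end{equation}

By Lemma~\ref{lem9}, we can select $\gg m/\log m$ good values of $i$ that differ pairwise by at least $\log_2(4L)$.
The corresponding inequalities \eqref{eq8.3} can be chained together.
Since $L^3\ll m^{0.06}$, they give $E(1)\le\exp(-\vert1-\omega\vert^2m^{0.93})$ for large~$m$.
The integral in the lemma has absolute value at most $E(1)^{1/2}$.
\end{proof}

\section{Proof of Theorem~\ref{thm3}}\label{sec9}

A theorem of Beck \cite{beck} implies that for almost every $\alpha\in\Rr^2$, the visiting number of any axis parallel rectangle for the first $n$ multiples of $\alpha$ differs from its expected value by $O(\log^3(n+2))$, uniformly over the rectangles.
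For almost every $(a,b)$, the vector $\alpha$ in \eqref{eq7.1} has this property, satisfies the conclusion of Lemma~\ref{lem9}, and makes $1,c,\alpha_1,\alpha_2$ linearly independent over the rationals.
Fix such a pair.
With $\overline{r}=c+\vert W\vert$, we then have
\begin{equation}\label{eq9.1}
r_n(\zeta)=n\overline{r}+O(\log^3(\vert n\vert+2)),
\end{equation}
uniformly in~$\zeta$.

Let $F(\zeta,u)=f(\zeta)\psi(u)$ be as in Section~\ref{sec5}, with $f$ a character of~$\Tt^2$.
Such functions and their images under the flow span~$L^2$.
For $n\ge0$, the quantity $a_n$ in \eqref{eq5.1}, with $f'=f$, satisfies
\[
\vert a_n(\theta)\vert=\left\vert\int_{\Tt^2}e(-\theta V_n(\zeta))\dd\zeta\right\vert.
\]
Let $\Phi$ be a smooth function with compact support in $\Rr\setminus\Zz$.
By \eqref{eq5.1},
\begin{equation}\label{eq9.2}
\int\Phi(\theta)e(\theta t)\dd\mu_{F,F}(\theta)=\sum_{n\in\Zz}\int\Phi(\theta)\vert\widehat{\psi}(\theta)\vert^2e(\theta t)a_n(\theta)\dd\theta.
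\end{equation}
The Fourier transform of $\Phi\vert\widehat{\psi}\vert^2$ decays rapidly, so the $n$-th term is bounded by a constant times $\sup_\zeta(1+\vert t-r_n(\zeta)\vert)^{-2}$.
In view of \eqref{eq9.1}, the terms with $\vert n\overline{r}-t\vert>(\log t)^4$ contribute $o(1)$ as $t\to\infty$.
There are $O((\log t)^4)$ other terms.
By Lemma~\ref{lem10}, each of them is $O(\exp(-c_1(\log t)^{9/10}))$, where $c_1>0$ depends on~$\Phi$.
Thus \eqref{eq9.2} tends to~$0$.
Letting $\Phi$ increase to the characteristic function of $\Rr\setminus\Zz$, we see that the restriction of $\mu_{F,F}$ to this set has a Fourier transform that vanishes at infinity.

It remains to consider atoms at integers.
An eigenfunction with frequency $j\in\Zz$ has the form $f_0(\zeta)e(ju)$, where
\[
f_0(\zeta+\alpha)=e(jr(\zeta))f_0(\zeta)=e(jc)f_0(\zeta).
\]
This forces $jc\in\Zz+\alpha_1\Zz+\alpha_2\Zz$, so that $j=0$ and $f_0$ is constant.
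Hence $\langle F_0\circ\varphi_t,F_0\rangle\to0$, where $F_0$ is $F$ minus its mean, and so $F_0\circ\varphi_t\to0$ weakly.
The functions with this last property form a closed invariant subspace, which therefore contains every function with mean~$0$.
The flow is mixing, and Theorem~\ref{thm3} is proved.

\begin{thebibliography}{99}

\bibitem{ACF}
F. Arana-Herrera, J. Chaika, G. Forni.
Weak mixing in rational billiards.
Preprint, 2024.

\bibitem{AF}
A. Avila, G. Forni.
Weak mixing for interval exchange transformations and translation flows.
\textit{Ann. of Math.} \textbf{165} (2007), 637--664.

\bibitem{beck}
J. Beck.
Probabilistic diophantine approximation, I. Kronecker sequences.
\textit{Ann. of Math.} \textbf{140} (1994).

\bibitem{BC}
J. Beck, W.W.L. Chen.
Superdensity and super-micro-uniformity in non-integrable flat systems.
arXiv:2109.04836.

\bibitem{BCY}
J. Beck, W.W.L. Chen, Y. Yang.
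Uniformity of geodesic flow in non-integrable $3$-manifolds.
arXiv:2403.19958.

\bibitem{DJ}
S. Dyatlov, L. Jin.
Dolgopyat's method and the fractal uncertainty principle.
\textit{Anal. PDE} \textbf{11} (2018), 1457--1485.

\bibitem{fayad}
B. Fayad.
Analytic mixing reparametrizations of irrational flows.
\textit{Ergodic Theory Dynam. Systems} \textbf{22} (2002), 437--468.

\bibitem{FFK}
B. Fayad, G. Forni, A. Kanigowski.
Lebesgue spectrum of countable multiplicity for conservative flows on the torus.
\textit{J. Amer. Math. Soc.} \textbf{34} (2021), 747--813.

\bibitem{FL}
K. Fr\k{a}czek, M. Lema\'nczyk.
Ratner's property and mixing for special flows over two-dimensional rotations.
arXiv:1002.2734.

\bibitem{katok}
A. Katok.
Interval exchange transformations and some special flows are not mixing.
\textit{Israel J. Math.} \textbf{35} (1980), 301--310.

\bibitem{KMS}
S. Kerckhoff, H. Masur, J. Smillie.
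Ergodicity of billiard flows and quadratic differentials.
\textit{Ann. of Math.} \textbf{124} (1986), 293--311.

\bibitem{KN}
L. Kuipers, H. Niederreiter.
\textit{Uniform Distribution of Sequences}.
Wiley, 1974.

\bibitem{OAI}
OpenAI.
Weak mixing of triangular billiards with an irrational angle.
Preprint, October 2026, github.com/openai/math.

\bibitem{RTY}
J.H. Reif, J.D. Tygar, A. Yoshida.
Computability and complexity of ray tracing.
\textit{Discrete Comput. Geom.} \textbf{11} (1994), 265--287.

\bibitem{roth}
K.F. Roth.
On irregularities of distribution.
\textit{Mathematika} \textbf{1} (1954), 73--79.

\bibitem{veech}
W.A. Veech.
Strict ergodicity in zero dimensional dynamical systems and the Kronecker--Weyl theorem mod~$2$.
\textit{Trans. Amer. Math. Soc.} \textbf{140} (1969), 1--33.

\bibitem{zorich}
A. Zorich.
Deviation for interval exchange transformations.
\textit{Ergodic Theory Dynam. Systems} \textbf{17} (1997), 1477--1499.

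\end{thebibliography}

\end{document}
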